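\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=0.9in]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{remark}{Remark}
\newcommand{\B}{\mathbb B}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\db}{\overline\partial}
\newcommand{\ddb}{\sqrt{-1}\partial\overline\partial}
\newcommand{\tM}{\widetilde M}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}
\title{Carath\'eodory hyperbolicity, fundamental groups and towers of coverings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
{\it We construct a smooth projective surface whose universal covering is strongly Carath\'eodory hyperbolic and whose fundamental group contains every finitely presented group. Hence strong Carath\'eodory hyperbolicity does not imply residual finiteness, which answers a question of Wong and Yeung. The main step is a Dehn filling theorem for bounded holomorphic functions: the quotient of the complex ball by a normal subgroup of a cocompact lattice, generated by suitable widely separated subgroups, has compact Carath\'eodory balls.}
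\end{abstract}

\section*{Introduction}
Call a complex manifold \emph{strongly Carath\'eodory hyperbolic} when its infinitesimal Carath\'eodory metric is nondegenerate and its Carath\'eodory pseudo-distance $d_C$ is a complete distance. Bounded symmetric domains and Teichm\"uller spaces are the basic examples. Wong and Yeung \cite{WY} extended the theorems of \cite{Na,No,HT} on level structures to quasi-projective quotients of such manifolds. Levels are replaced there by a tower of finite coverings whose groups have trivial intersection. Such a tower exists exactly when the fundamental group is residually finite, and they ask whether this follows from strong Carath\'eodory hyperbolicity of the universal covering.

Our first main result shows that it does not, and that the hypothesis places no restriction at all on the finitely presented subgroups.

\begin{theorem}\label{MT1}
There is a smooth complex projective surface $M$ with the following properties.
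\begin{enumerate}
\item[(i).] The universal covering $\tM$ is strongly Carath\'eodory hyperbolic, and its closed Carath\'eodory balls are compact.
\item[(ii).] Every finitely presented group embeds in $\pi_1(M)$.
\end{enumerate}
In particular $\pi_1(M)$ is not residually finite, and $M$ supports no tower of coverings.
\end{theorem}

\begin{remark}
(a) By (i), $\tM$ is Stein. The surface $M$ lies in a product of curves of genus $2$, so $K_M$ is ample. By compactness, the K\"ahler--Einstein metric is comparable to the Carath\'eodory metric, as required in \cite{WY}. Products with curves give examples in all higher dimensions.

\noindent (b) By (ii), $\pi_1(M)$ is not linear and has unsolvable word problem. It does have many finite quotients. We do not obtain a bounded domain as $\tM$.
\end{remark}

The difficulty is to produce bounded holomorphic functions which detect elements of $\pi_1(M)$ that die in every linear representation. Our second main result does this. Let $\B$ be the unit ball of $\mathbb C^n$ with its invariant distance $d$. A \emph{real form} is a translate of $\B\cap\mathbb R^n$ by an automorphism.

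\begin{theorem}\label{MT2}
Let $\Gamma_0\subset\operatorname{Aut}(\B)$ be a cocompact lattice, and let $\Lambda\subset\Gamma_0$ preserve a real form $P$ and act cocompactly on it. Let $H\triangleleft\Lambda$, and suppose that each nontrivial element of finite order in $H$ has only one fixed point in $\B$. Then there is $\rho>0$ with the following property. Let $\Lambda\subset\Gamma\subset\Gamma_0$ be a group with
\begin{equation}\label{collar}
d(P,\gamma P)\ge\rho\qquad\text{for all }\gamma\in\Gamma-\Lambda,
\end{equation}
and let $K$ be the normal closure of $H$ in $\Gamma$. Then $K\cap\Lambda=H$, bounded holomorphic functions separate the points of $Y=\B/K$, and the closed Carath\'eodory balls of $Y$ are compact.
\end{theorem}

To obtain a projective manifold, we need $H$ to be generated by \emph{point reflections}, that is, by conjugates of $z\mapsto -z$. We record the required groups as a third result.

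\begin{theorem}\label{MT3}
For every finitely presented group $A$, there are $n,\Gamma_0,P,\Lambda,H$ as in Theorem \ref{MT2} such that:
\begin{enumerate}
\item[(a).] $H$ is generated by point reflections, and $A$ embeds in $\Lambda/H$;
\item[(b).] every nontrivial element of finite order in $\Lambda$ is a point reflection;
\item[(c).] for every $\rho$ there is a subgroup $\Gamma\supset\Lambda$ of finite index in $\Gamma_0$ which satisfies \eqref{collar}, and whose nontrivial elements have fixed loci of complex codimension at least $3$.
\end{enumerate}
\end{theorem}

Projective manifolds with non-residually finite fundamental group were first found by Toledo \cite{To}, see also \cite{Tr}. Recently Hu and Wu \cite{HW} gave examples with Stein universal covering and no finite coverings. To our knowledge, none of these is known to be Carath\'eodory hyperbolic. Panov and Petrunin \cite{PP} realized all finitely presented groups by killing torsion in real hyperbolic lattices, and Kapovich \cite{Ka} complexified their construction to obtain singular projective varieties. We follow their idea. However, \eqref{collar} requires $\Lambda$ to be separable in a complex lattice, which is not clear for their groups. We therefore let the dimension vary and use Slofstra's embedding theorem \cite{Sl}. Torsion is controlled with a theorem of Stover and Toledo \cite{ST}.

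The equality $K\cap\Lambda=H$ is a statement of the kind proved in \cite{Os,GM}, and our exhaustion of $\B$ is a version of the windmills of \cite{DGO}. For holomorphic functions on coverings of a fixed strongly pseudoconvex domain, see \cite{GHS,Br}. In Theorem \ref{MT2} the limit set of a nontrivial $K$ is the whole sphere when $\Gamma$ is a lattice, so no such boundary is available. We approximate $K$ by subgroups $G_j$ preserving convex sets, and attach to each convex set a pseudoconvex domain $\Omega_j\supset\B$. Turning a $G_j$-invariant function into a $G_{j+1}$-invariant one costs a fixed factor in its gradient, while restriction from $\Omega_j$ to $\Omega_{j+1}$ gains a much larger factor. The corrections are therefore summable.

The domains are introduced in \S\ref{dom}, and the $\db$-equation is solved on them in \S\ref{dbar}. The exhaustion and its weights occupy \S\ref{exh}, and the iteration is carried out in \S\ref{ext}. The arithmetic groups are constructed in \S\ref{grp}. The three theorems are proved in \S\ref{pf}.

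\section{Domains attached to convex sets}\label{dom}
We view $\B\subset\mathbb P^n$ as the set of negative lines for a Hermitian form of signature $(n,1)$. Points $c\in\B$ are represented by vectors of norm $-1$, so that $\cosh d(c,c')=|\ip c{c'}|$. The curvature lies in $[-4,-1]$, and balls of radius $r$ have volume $O(e^{2nr})$. Put $\omega=-\ddb\log(-\ip zz)$, and write $N_r$ for the closed $r$-neighbourhood. The \emph{chart at $c$} is the affine chart, unique up to a unitary map, in which $c=0$ and $\B$ is the unit ball. Constants $C$ and $O(1)$ depend only on $n,\Gamma_0,\Lambda,H$.

A \emph{convex body} is a set $W=N_1(W^\circ)$ with $W^\circ\subset\B$ nonempty, closed and convex. Let $E_W\supset\B$ be the set of $z\in\mathbb P^n$ with $\inf_{c\in W}|\ip zc|>0$. This infimum is attained. Otherwise $z$ would be orthogonal to a point at infinity of $W$, and $\ip zc$ would tend to $0$ along a ray in $W$.

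Take the chart at a point $c\in W$. If $z=(1,\zeta)$ and $c'\in W$ has coordinate $w$, then
\begin{equation}\label{chart}
|\ip z{c'}|=|1-\zeta\cdot\overline w|\cosh d(c,c').
\end{equation}
Since $W$ is star-shaped in this chart, $c$ realizes the infimum if and only if $\operatorname{Re}\zeta\cdot\overline w\le0$ for all $w\in W$. The minimizer is then unique, and we call it $\pi_W(z)$. It lies on $\partial W$ if $z\notin W$. On $\B$, $\pi_W$ is the nearest point projection.

If $|\zeta|\le2$ in the chart at $\pi_W(z)$, the \emph{box} around $z$ is the set $\{|\zeta'-\zeta|<1/4\}$ in that chart. On the box,
\begin{equation}\label{box}
3/4\le|1-\zeta'\cdot\overline w|\le4\qquad(w\in W).
\end{equation}
So the box lies in $E_W$, and its image under $\pi_W$ has bounded diameter. Define
\[
I_W(z)=\int_W|\ip zc|^{-2n-2}\,dV(c),\qquad \omega_W=\ddb\log I_W,\qquad \tau_W=\ip zz\, I_W(z)^{1/(n+1)}.
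\]
By \eqref{chart} and \eqref{box}, $\log I_W$ and each of its derivatives are uniformly bounded on boxes. The matrix of $\omega_W$ is the covariance matrix of $(n+1)\overline w/(1-\zeta'\cdot\overline w)$ for the probability measure proportional to the integrand. As $W$ contains a unit ball near $c$, the form $\omega_W$ is uniformly equivalent to the Euclidean metric on boxes.

By \eqref{chart}, $\tau_W\ge1/C$ wherever $|\zeta|\ge2$. On a box, $\tau_W$ is $|\zeta'|^2-1$ times a positive function whose logarithm has bounded derivatives. Hence there are constants $a,\kappa>0$ such that $|\zeta|\le2$ on $\{\tau_W\le4\kappa\}$, and such that on $\{|\tau_W|\le4\kappa\}$ the function $\tau_W$ increases radially and
\begin{equation}\label{shell}
\ddb e^{a\tau_W}\ge\omega_W/C.
\end{equation}
Put
\[
\Omega_W=\{\tau_W<\kappa\},\qquad\Omega_W^+=\{\tau_W<3\kappa\}.
\]
Both domains contain $\B$. In either of them, two points $z,z'$ are joined by a \emph{standard path}: go radially to $\pi_Wz$, along the geodesic to $\pi_Wz'$, and radially to $z'$. Its $\omega_W$-length is at most $C(d(\pi_Wz,\pi_Wz')+1)$, and it projects to that geodesic. All these constructions commute with $\operatorname{Aut}(\B)$.

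\begin{lemma}\label{compare}
Let $W\subset W'$ be convex bodies, let $z\in\Omega^+_{W'}$, and put $t=d(\pi_{W'}z,W)$. Then at $z$,
\[
\tfrac1{2n+2}\log(I_{W'}/I_W)=t+O(1),\qquad \omega_W\le Ce^{-2t}\omega_{W'}.
\]
The derivatives of $\log(I_{W'}/I_W)$ are uniformly bounded on the boxes of $W'$.
\end{lemma}
\begin{proof}
Use the chart at $c=\pi_{W'}z$, and let $c_0=\pi_W(c)$ have coordinate $w_0$. For $c'\in W$, \eqref{chart} in the chart at $c_0$ gives $\cosh d(c,c')\ge\cosh t\cosh d(c_0,c')$. Hence $d(c,c')=t+d(c_0,c')+O(1)$. The statements about $I_W$ follow from this and \eqref{box}. The same inequality, with \eqref{chart} in the chart at $c$, gives $|1-w_0\cdot\overline w|\le\cosh^{-2}t$. So $W$ has Euclidean diameter $O(e^{-t})$, and the covariance matrix above is $O(e^{-2t})$.
\end{proof}

On $\B$, put $\lambda_W=-\frac12\log(-\tau_W)$. The case $W'=\B$ of the lemma shows that $\lambda_W=d(\cdot,W)+O(1)$, that its derivatives are bounded with respect to $\omega$, and that
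\begin{equation}\label{lambda}
\ddb\lambda_W=\tfrac12\omega-\tfrac1{2n+2}\omega_W\ge\tfrac13\omega\qquad\text{outside }N_C(W).
\end{equation}

\section{Uniform estimates for $\db$}\label{dbar}
The following lemma is proved by the method of Agmon, compare \cite{De}.

\begin{lemma}\label{solve}
Let $G\subset\Gamma_0$ preserve a convex body $W$. Let $\psi\le0$ be a smooth $G$-invariant function on $\Omega_W^+$ with $\ddb\psi\ge\omega_W$. Let $\eta$ be a smooth, $\omega_W$-bounded, $G$-invariant, $\db$-closed $(0,1)$-form on $\Omega_W^+$, with $\psi\ge-B$ on its support. Then $\eta=\db u$ for a $G$-invariant function $u$ with
\[
|u(z)|\le C_B\sup_y|\eta(y)|_{\omega_W}\,e^{-d(\pi_Wy,\pi_Wz)}\qquad\text{on }\{\tau_W\le2\kappa\}.
\]
Suppose that $\Xi\subset\B$ consists of at most two $G$-orbits, at $\omega_W$-distance at least $r>0$ from the support of $\eta$. Then we may also require $u=0$ on $\Xi$, with a constant $C_{B,r}$.
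\end{lemma}
\begin{proof}
Let $\chi$ be smooth, convex and nondecreasing, constant below $e^{-a\kappa}$ and equal to the identity above $1$. By \eqref{shell}, $v=-\log(e^{3a\kappa}-\chi(e^{a\tau_W}))$ satisfies $\ddb v\ge\sqrt{-1}\partial v\wedge\db v$. Boxes have uniform size, so $\widehat\omega=\omega_W+\ddb v$ is a complete K\"ahler metric on $\Omega_W^+$.

Let $d\nu$ be $I_W$ times the Euclidean volume, which does not depend on the chart. Give $(0,q)$-forms the norm $\|\beta\|^2=\int|\beta|_{\widehat\omega}^2e^{-m(\psi+v)}d\nu$. They are $(n,q)$-forms with values in the anticanonical bundle, whose curvature is now at least $(m-1)\widehat\omega$. With $D=\db+\db^*$, the Bochner--Kodaira inequality gives $\|D\beta\|^2\ge(m-1)\|\beta\|^2$ for $q\ge1$. So $\mathcal T=\db^*D^{-2}$ is bounded and commutes with $G$, and $\db\mathcal T+\mathcal T\db=1$ on compactly supported $(0,1)$-forms.

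Let $g$ be a bounded smooth real function with $|dg|\le C$. Then $e^gDe^{-g}=D+J$, with $J$ skew-adjoint and $\|J\|\le C$. For $\beta=e^gD^{-2}\alpha$ we have
\[
\operatorname{Re}(e^g\alpha,\beta)=\|D\beta\|^2-\|J\beta\|^2 .
\]
For a large constant $m\ge n$, it follows that $\|e^g\mathcal T\alpha\|\le\|(D+J)\beta\|\le\|e^g\alpha\|$. By truncation this extends to unbounded $g$ when $\alpha$ has compact support.

For $c\in W$, put $\ell_c=\log|\ip zc|+\frac1{2n+2}\log I_W$. This function has bounded gradient and equals $d(\pi_Wz,c)+O(1)$. The integral $\int e^{-(2n+2)\ell_c}d\nu$ is the Euclidean volume of $\Omega_W^+$ in the chart at $c$. It is bounded, because $\ip zz\le3|\ip z{\pi_Wz}|^2\le3|\ip zc|^2$. With $g=-(n+2)\ell_c$, we get
\[
\|e^g\eta\|\le C_B\sup|\eta|_{\omega_W}e^{-\ell_c}.
\]
Take compactly supported cut-off functions $\chi_k\to1$ with $\sup|d\chi_k|\to0$. Then $\mathcal T(\chi_k\eta)$ converges in each of these weighted norms to a solution $u$ of $\db u=\eta$. The limit does not depend on the $\chi_k$, so it is $G$-invariant. Now take $c=\pi_Wz$. On a small ball around $z$ we have $e^{-m(\psi+v)}\ge1/C$, and $|u(z)|$ is bounded by a constant times the $L^2$ norm of $u$ plus the supremum of $|\db u|$ there. This proves the estimate.

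For the last assertion, take in the box around each $\xi\in\Xi$ a fixed radial cut-off of $\log(|\zeta'-\xi|^2+\varepsilon)$. These boxes have bounded overlap, since $\Gamma_0$ is cocompact. Add their sum to $C\psi$, apply the above, and let $\varepsilon\to0$ along a subsequence. Near $\xi$ the limit $u$ is holomorphic and $|u|^2|\zeta'-\xi|^{-2m}$ is integrable. Hence $u(\xi)=0$.
\end{proof}

\section{An exhaustion of the ball}\label{exh}
We work in the setting of Theorem \ref{MT2}, with $\rho=10T$. The number $T$ is taken large compared with all the constants below. \emph{These constants do not depend on $T$, on $\Gamma$, or on the step of the construction.} Call the translates $Q=\gamma P$, $\gamma\in\Gamma$, \emph{planes}, and put $H_Q=\gamma H\gamma^{-1}$.

\subsection{The convex sets}
We use two standard facts about $\B$. First, there is $D_0$ with the following property. Consider a broken geodesic whose angles are at least $\pi/2$ and whose segments, except possibly the first and last, have length at least $D_0$. It stays within Hausdorff distance $C$ of the geodesic joining its ends $x,y$, and has length at most $2d(x,y)+C$ (cf.\ \cite[III.H.1]{BH}). Second, the convex hull of a $C$-quasiconvex set lies in a uniformly bounded neighbourhood of that set \cite[\S2.5]{Bo}.

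There is a constant $s$ such that
\begin{equation}\label{move}
d(x,hx)\ge D_0\qquad\text{for }h\in H-\{1\}\text{ and }d(x,P)\ge s.
\end{equation}
Indeed, suppose that this fails along a sequence with $d(x,P)\to\infty$. Conjugating by $\Lambda$, we keep the projections of $x$ to $P$ bounded. By discreteness we may then assume that $h$ is constant. So $h$ fixes a point of $\partial\B-\partial P$, and with it the normal ray from $P$ to that point. This contradicts the hypothesis on $H$.

We construct increasing convex bodies $W_j$, groups $G_j$ and sets of planes $\mathcal A_j$ such that:
\begin{quote}
$(*)$ \ $G_j$ is generated by the $H_Q$ with $Q\in\mathcal A_j$, it preserves $W_j$ and $\mathcal A_j$, and $d(Q,W_j)\ge2T$ for every plane $Q\notin\mathcal A_j$.
\end{quote}
Start with $W_0=N_1(P)$, $G_0=H$ and $\mathcal A_0=\{P\}$. In the inductive step we drop the index $j$ and use a prime for $j+1$.

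Put $V=N_T(W)$. Let $\mathcal N$ be the set of planes $Q\notin\mathcal A$ with $d(Q,V)\le3T$. For $Q\in\mathcal N$, the \emph{bridge} $b_Q$ is the shortest segment from $V$ to $N_s(Q)$, and $x_Q\in V$ is its foot. The \emph{star} of $Q$ is $N_s(Q)\cup H_Qb_Q$. Let $F$ be the free product of the $H_Q$, $Q\in\mathcal N$, acting on $\B$. The $F$-translates of stars are also called stars. Define
\[
G'=\langle G,H_Q:Q\in\mathcal N\rangle,\qquad \mathcal A'=G'(\mathcal A\cup\mathcal N),\qquad \mathcal X=FV\cup\{\text{all stars}\},
\]
and let $W'$ be the $1$-neighbourhood of the closed convex hull of $\mathcal X$.

Form an abstract tree of spaces from copies of $V$ indexed by $k\in F$ and copies of $N_s(Q)$ indexed by the cosets $kH_Q$, joined by copies of $kb_Q$. It maps onto $\mathcal X$. Its geodesics map to broken geodesics of the kind above. Indeed, bridges are normal to the convex sets they join and have length at least $T-s$. Distinct feet on $V$ are at least $\rho-6T$ apart, and distinct feet on $N_s(Q)$ are at least $D_0$ apart by \eqref{move}. The two standard facts now give the following.

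\begin{lemma}\label{tree}
(a) $W'\subset N_\delta(\mathcal X)$ for a constant $\delta$.

\noindent (b) The sets $kV$, $k\in F$, are pairwise at least $T/2$ apart. In particular $G'=F\rtimes G$, and an element of $G'$ which does not move $V$ off itself lies in $G$.

\noindent (c) Distinct cosets $kH_Q$ give distinct planes, so their stars are at least $4T$ apart.

\noindent (d) Let $r\le T/4$. A point of a star within distance $r$ of $V$ lies on some $b_Q$, within $2r+C$ of $x_Q$. A point within distance $r$ of two bridges of one star is within $C(r+1)$ of its plane.\qed
\end{lemma}

A plane outside $\mathcal A'$ is at distance at least $3T$ from $\mathcal X$, so $(*)$ persists. As $N_T(W_j)\subset W_{j+1}$, we have $\bigcup W_j=\B$, and therefore $\bigcup G_j=K$. We write $\pi_j,\omega_j,\Omega_j,\dots$ for the objects attached to $W_j$, and $V_j=N_T(W_j)$.

\subsection{The weights}
\begin{lemma}\label{well}
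Let $X$ be $P$, or the union of the stars of one step. Given constants $r,B$, there is a smooth function $w$ on $\B$, invariant under $H$ or $G'$ respectively, such that
\[
\ddb w\ge B\omega\ \text{ on }N_r(X),\qquad \ddb w\ge-\omega/30\ \text{ on }\B.
\]
It is bounded by a constant $C_{r,B}$ and supported within distance $C_{r,B}$ of $X$.
\end{lemma}
\begin{proof}
For $Q=\B\cap\mathbb R^n$, put $p=|1-\sum z_i^2|/(1-|z|^2)=\cosh2d(z,Q)$. Then $\ddb\log p=\omega$, and $\log p$ has bounded derivatives. So $-p^{-\varepsilon}$ is strictly plurisubharmonic for a small constant $\varepsilon$. For a bridge $b$, consider $-\int_b\cosh^{-2}d(\cdot,c)\,dc$. Here $-\cosh^{-2}d(\cdot,c)=|\zeta|^2-1$ in the chart at $c$.

In both cases we have a bounded plurisubharmonic function. Its Levi form is uniformly positive on any fixed neighbourhood of $Q$ or $b$, and it tends to $0$ uniformly in $C^2$ away from that set. Multiply it by a large constant and cut it off far away, by a function of $\lambda_{N_1(Q)}$ or $\lambda_{N_1(b)}$. This treats a single plane or bridge, with error $\omega/60$.

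Add up the functions of the bridges. Within one star their supports have bounded overlap, since the bridges form one orbit of a subgroup of $\Gamma_0$. By Lemma \ref{tree}(d), the supports are disjoint outside a bounded neighbourhood of the plane. On that neighbourhood we correct the sum by the function of the plane, with larger constants. Different stars do not interact.
\end{proof}

\begin{proposition}\label{weight}
There is a bounded smooth $G_j$-invariant function $\psi_j\le0$ on $\Omega_j^+$ with $\ddb\psi_j\ge\omega_j$. For $j\ge1$, it satisfies $\psi_j\ge-C$ outside $G_jV_{j-1}$.
\end{proposition}
\begin{proof}
We first construct bounded smooth $G_j$-invariant functions $v_j$ on $\B$, supported in $N_L(W_j)$ for a constant $L$, with
\[
\ddb(\lambda_j+v_j)\ge\omega/4,\qquad v_j\le C,\qquad v_j\ge-C\text{ outside }G_jV_{j-1}\ \ (j\ge1).
\]
For $j=0$, use \eqref{lambda} and Lemma \ref{well}. Suppose that $v=v_j$ is given. Let $\beta=\beta_0((\lambda-T)/R)$, where $\beta_0$ decreases from $1$ to $0$ on $[1,2]$ and $R$ is a large constant. Put
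\[
v^*=\sum_{k\in F}\big[\beta\cdot(\lambda+v-T-\lambda')\big]\circ k^{-1}.
\]
The terms have disjoint supports by Lemma \ref{tree}(b). Where $\beta=1$, we have $\lambda'+v^*=\lambda+v-T$.

Let $X$ be the union of the stars. Where $0<\beta<1$ we have $v=0$. If the point is also outside $N_{3R}(X)$, then $\lambda-T-\lambda'=O(1)$ independently of $R$, by Lemma \ref{tree}(a). There \eqref{lambda} gives $\ddb(\lambda'+v^*)\ge(\frac13-C/R)\omega\ge\frac3{10}\omega$. Outside $N_{3R}(X)$ and outside the supports of the terms, \eqref{lambda} applies to $\lambda'$ directly. On $N_{3R}(X)$, the Levi form is at least $-C\omega$.

Take $v'=v^*+w$, with $w$ from Lemma \ref{well}. Its support determines $L$, independently of $j$ and $T$. Since $T$ is large, $w$ vanishes on $G'N_L(W)$, and the bound on the Levi form follows. On $N_L(W)$ we have $v'\le L+C-T\le0$. Off $G'N_L(W)$ the function $v$ does not enter, and the upper and lower bounds are clear. This completes the induction.

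Choose a small constant $\kappa_1<\min(\kappa,1/2a)$ with $N_L(W_j)\subset\{\tau_j<-2\kappa_1\}$. Near $\tau=-\kappa_1$, the function $-\frac12\log(-\tau)$ is a strictly convex increasing function of $e^{a\tau}$. Let $\Phi(\tau)$ equal it for $\tau\le-\kappa_1$, and continue $\Phi$ smoothly to $[-\kappa_1,3\kappa]$ as a convex increasing function of $e^{a\tau}$. By \eqref{shell} and the inequality $\omega_j\le C\omega$, we have $\ddb(\Phi(\tau_j)+v_j)\ge\omega_j/C$. The function $\Phi(\tau_j)$ is uniformly bounded. It remains to multiply by a constant and subtract a constant.
\end{proof}

\section{Extension of holomorphic functions}\label{ext}
Let $Z_j=\{z\in\Omega_j:d(\pi_jz,\partial W_j)\le T/2\}$. This set contains $\Omega_j-W_j$. Let $\mathcal O_j$ be the space of $G_j$-invariant holomorphic functions on $\Omega_j$ for which
\[
\|f\|_j=\sup_{Z_j}|df|_{\omega_j}<\infty .
\]

\begin{proposition}\label{step}
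There are a number $\epsilon=Ce^{-T/3}$ and a map $\Pi:\B\to\B$ with the following properties. The map $\Pi$ is the identity on $W_j$, and $\Pi^{-1}(W_j)\subset G_{j+1}W_j$. For each $f\in\mathcal O_j$ there is $f'\in\mathcal O_{j+1}$ with
\[
\|f'\|_{j+1}\le\epsilon\|f\|_j,\qquad |f'-f\circ\Pi|\le\epsilon\|f\|_j\ \text{ on }\B.
\]
We may require $f'=f$ at two given points of $W_j$.
\end{proposition}
\begin{proof}
If $z\in\Omega'^+-\B$, then $\pi'z\in\partial W'$ is at distance at least $T$ from $W$. So $\tau\le Ce^{-2T}\tau'$ at $z$, by Lemma \ref{compare}. Hence $\Omega'^+\subset\Omega$. Put $e=e^{-T/3}\|f\|_j$. The same lemma gives
\begin{equation}\label{gain}
|df|_{\omega'}\le Ce\qquad\text{at all }z\in\Omega'^+\text{ with }d(\pi'z,W)\ge T/3.
\end{equation}

Fix a large constant $R>\delta$. A suitable function of $\log(I_{W'}/I_V)$ gives a $G$-invariant cut-off function $\theta$ on $\Omega'^+$ with bounded gradient, equal to $1$ where $d(\pi'z,V)\le R$ and to $0$ where $d(\pi'z,V)\ge3R$. The functions $\theta_k=\theta\circ k^{-1}$, $k\in F$, have disjoint supports. If $d(\pi'z,FV)>R$, then $\pi'z$ is within $\delta$ of a unique star. That star is indexed by a coset $kH_Q$ with $Q\in\mathcal N$, and we put $x(z)=x_Q$. Define
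\[
\widetilde f(z)=\sum_k\theta_k(z)f(k^{-1}z)+\Big(1-\sum_k\theta_k(z)\Big)f(x(z)).
\]
This function is smooth and $G'$-invariant. Put $\Pi z=k^{-1}z$ if $d(\pi'z,kV)\le3R$ for some $k$, and $\Pi z=x(z)$ otherwise. The stated properties of $\Pi$ are immediate.

Where $R<d(\pi'z,V)\le3R$, Lemma \ref{tree}(d) gives $d(\pi'z,x(z))\le C$. Integrating \eqref{gain} along a standard path, we get $|f(z)-f(x(z))|\le Ce$. Therefore
\[
|\widetilde f-f\circ\Pi|\le Ce,\qquad|\db\widetilde f|_{\omega'}\le Ce,
\]
and $\db\widetilde f$ vanishes on $G'V$. By Proposition \ref{weight} and Lemma \ref{solve}, $\db\widetilde f=\db u$ with $u$ invariant and $|u|\le Ce$ on $\{\tau'\le2\kappa\}$. We may assume that $u$ vanishes at the two given points, because their orbits are far from the support of $\db\widetilde f$.

Put $f'=\widetilde f-u$. For $z\in Z'$ we have $d(\pi'z,G'W)\ge T/2$. By \eqref{gain}, $f'$ varies by at most $Ce$ on a ball of fixed radius around $z$. Cauchy's estimate gives $\|f'\|_{j+1}\le Ce$.
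\end{proof}

We may assume $\epsilon\le1/2$. Starting from $f=f_j\in\mathcal O_j$, we obtain functions $f_i\in\mathcal O_i$ for $i\ge j$. They converge locally uniformly on $\B$ to a $K$-invariant holomorphic function $\widehat f$. For $y\in W_l$ with $l$ large, let $\Pi_iy$ be the result of applying the maps $\Pi$ of the steps $l-1,\dots,i$ in turn. This does not depend on $l$. For $i\ge j$,
\begin{equation}\label{hat}
\|f_i\|_i\le2^{j-i}\|f\|_j,\qquad|\widehat f-f_i\circ\Pi_i|\le2\epsilon\|f_i\|_i\ \text{ on }\B.
\end{equation}
Moreover, $\Pi_i$ is the identity on $W_i$, and $\Pi_iy\notin W_i$ if $y\notin KW_i$.

\section{Groups generated by point reflections}\label{grp}
\subsection{Solution groups}
Every finitely presented group embeds in a finitely presented acyclic group \cite{BDM}. So we may assume $H_1(A,\Z)=H_2(A,\Z)=0$. Then every central extension of $A$ splits. Consequently, if $A$ embeds in a group, it embeds in every central extension of that group.

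Let $\mathcal E$ be a finite list of triples of variables. Its \emph{solution group} $S(\mathcal E)$ is generated by the variables, subject to $x^2=1$ for each variable and $xyz=1$ for each triple. The entries of a triple then commute. We also regard a triple as the vector $x+y+z$ over $\F_2$.

\begin{lemma}\label{system}
The group $A$ embeds in some $S(\mathcal E)$ such that every nonempty sum of triples of $\mathcal E$ involves at least three variables.
\end{lemma}
\begin{proof}
Slofstra \cite{Sl} proved that every finitely presented group embeds in the solution group of a binary linear system. Such a group is generated by finitely many involutions. Its relations say that certain pairs commute and that certain products of commuting generators are trivial. By introducing variables for products, we write it as $S(\mathcal E_0)$, where entries may be repeated in a triple.

Let $x_s$ be the variables of $\mathcal E_0$. For each position $p$ in a triple of $\mathcal E_0$, let $x_{s(p)}$ be its entry. Take new variables $y_p,z_p,c_{ps}$. Let $\mathcal E$ consist of the triples
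\[
(y_p,y_{p'},y_{p''}),\qquad(x_{s(p)},y_p,z_p),\qquad(z_p,x_s,c_{ps})\quad(s\ne s(p)),
\]
where $p,p',p''$ are the positions of one triple of $\mathcal E_0$. In $S(\mathcal E)$ each $z_p$ commutes with each $x_s$, and killing the $z_p$ gives $S(\mathcal E_0)$. So the $x_s$ generate a central extension of $S(\mathcal E_0)$, which contains $A$.

If a sum uses a triple of the first kind, then for each of its three positions one of $y_p,z_p,c_{ps}$ survives. Otherwise each triple in the sum has a variable of its own, and two triples share at most one variable. In both cases three variables survive.
\end{proof}

\subsection{Roots and frames}
Take one index $a\in\{1,\dots,n\}$ for each position in a triple of $\mathcal E$, and let $x_a$ be the variable in that position. Add one unused index if necessary, so that $n\ge4$ is even. Let $\phi=(1+\sqrt5)/2$. On $\Z[\phi]^{n+1}$, with basis $e_0,\dots,e_n$, consider the form $-\phi t_0^2+t_1^2+\dots+t_n^2$ studied in \cite{Bu}. Its Galois conjugate is definite. Let $\Gamma_0$ be the unitary group of its Hermitian extension to $\Z[e^{2\pi\sqrt{-1}/5}]$, and let $P$ be the set of real points of $\B$. Let $\Lambda_2$ be the group of real elements of $\Gamma_0$ congruent to $1$ modulo $2$. Then $\Gamma_0$ and $\Lambda_2$ act cocompactly on $\B$ and $P$.

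A \emph{root} is a real integral vector $u$ of norm $1$. It has a projector $p_u=\ip\cdot u u$, a reflection $1-2p_u\in\Lambda_2$, a \emph{wall} $u^\perp\cap P$, and a \emph{colour} $u\bmod2\in\F_4^{n+1}$. If two distinct walls meet, the inner product of their roots has absolute value less than $1$ at both real places, so it is zero.

We use the construction of homomorphisms by crossing walls, as in \cite{Mi,BHW}. Assign to each colour an element of order at most $2$ in some group, so that walls which meet receive commuting elements. Fix $o\in P$ close to $e_0$ and on no wall. Send $\lambda\in\Lambda_2$ to the product of the elements of the walls crossed by a generic path from $o$ to $\lambda o$. Walls meet orthogonally, so the product is independent of the path. As $\Lambda_2$ preserves colours, this defines a \emph{crossing homomorphism}.

Consider the following roots, where $(i,j,k)$ are the indices of a triple:
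\begin{gather*}
f_a=e_0+\phi e_a,\qquad g_{ab}=\phi(e_0+e_a+e_b),\\
h_i=\phi^2(e_0+e_i)+\phi(e_j+e_k),\qquad h_j=\phi^2(e_0+e_j)+\phi(e_i+e_k).
\end{gather*}
A \emph{link} is a pair of distinct indices carrying the same variable. Let $\mathcal R$ consist of $e_1,\dots,e_n$, the $f_a$ for all positions, the $g_{ab}$ for all links, and $g_{ik},g_{ij},h_i,h_j$ for all triples. Using $\phi^2=\phi+1$, one finds that every inner product in $\mathcal R$ is $0$ or $\pm\phi^m$. The orthogonal pairs are exactly: $e_a$ with any root not involving $e_a$, and
\[
f_a\perp g_{ab},\qquad h_i\perp f_i,\,g_{ij},\,g_{ik},\,h_j,\qquad h_j\perp f_j,\,g_{ij}.
\]
Here $g_{ab}=g_{ba}$. In particular, roots of $\mathcal R$ that are orthogonal modulo $2$ are orthogonal. They also have distinct colours.

A \emph{frame} is a set of $n$ mutually orthogonal roots. The product of its reflections is a point reflection. We select two frames for each link and four for each triple:
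\begin{gather*}
\{f_a,g_{ab}\},\quad\{f_b,g_{ab}\};\\
B_1=\{f_k,g_{ik},e_j\},\quad B_2=\{f_i,g_{ik},h_i\},\quad B_3=\{h_i,g_{ij},h_j\},\quad B_4=\{f_j,g_{ij},h_j\}.
\end{gather*}
Each is to be completed by the $e_c$ with $c\ge1$ outside the link or triple. Let $H$ be the normal closure in $\Lambda_2$ of the corresponding point reflections.

\begin{proposition}\label{embed}
The group $A$ embeds in $\Lambda_2/H$.
\end{proposition}
\begin{proof}
Denote the class of a reflection in $\Lambda_2/H$ by its root. The frames of a link give $f_a=f_b$. The frames $B_1,B_2$ give $f_ke_j=f_ih_i$, and $B_3,B_4$ give $h_i=f_j$. So $f_kf_if_j=e_j$. The element $e_j$ commutes with every $f_a$ for $a\ne j$, and hence also with $f_j$. Let $\widetilde S$ be the group generated by the $f_a$, and let $Z$ be its central subgroup generated by these $e_j$. Then $x_a\mapsto f_a$ defines a surjection $S(\mathcal E)\to\widetilde S/Z$. It suffices to construct its inverse.

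Assign $x_a$ to the colour of $f_a$, and to the colour of $g_{ab}$ for a link. For a triple, assign $x_k$ to $g_{ik}$, and $x_j$ to $h_i$ and $g_{ij}$. Assign $1$ to all other colours. By the list of orthogonal pairs, this defines a crossing homomorphism $\Lambda_2\to S(\mathcal E)$. The product of the values over each selected frame is $1$, and the walls of a frame are the only walls through its centre. So the homomorphism kills $H$. It also kills the $e_j$.

It remains to see that $f_a$ maps to $x_a$. The point of its wall nearest to $e_0$ is $e_0+e_a$. The walls through these two points are those of $f_a$ and of the $e_c$. Suppose that a root $u$ strictly separates the two points. We may assume $u_0>0$ and $u_a>\phi u_0$. As $u_a^2\le1+\phi u_0^2$, we get $u_0<1$. The conjugate of $u_0$ has absolute value at most $\sqrt\phi$, by definiteness. So $u_0$ is a unit $\phi^{-m}$ with $m\ge1$. Its conjugate then has absolute value at least $\phi$, a contradiction.
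\end{proof}

Identify subsets of $\mathcal R$ with vectors over $\F_2$. Let $\mathcal C$ be the span of the selected frames.

\begin{lemma}\label{clique}
If $\sigma\in\mathcal C$ consists of mutually orthogonal roots, then $|\sigma|$ is $0$ or $n$.
\end{lemma}
\begin{proof}
The frames of a link add up to $f_a+f_b$, and those of a triple to $f_i+f_j+f_k+e_j$. Let $\mathcal C_0$ be the span of these sums. By Lemma \ref{system}, an element of $\mathcal C_0$ containing at most two roots $f$ is $0$, or is $f_a+f_b$ for a link.

Write $\sigma$ as a sum of frames. If a link or triple contributes some but not all of its frames, then $\sigma$ contains one of its roots $g$ or $h$. Such roots from different links or triples are not orthogonal, so this happens at most once. The sums $B_1+B_3$ and $B_1+B_4$ and their complements are excluded, since they contain both $g_{ik}$ and $g_{ij}$. Hence $\sigma=\sigma_1+\sigma_0$, where $\sigma_0\in\mathcal C_0$ and $\sigma_1$ is $0$, a frame, or $B_3+B_4=h_i+f_j$.

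Each of $\sigma,\sigma_1$ contains at most one root $f$. So $\sigma$ arises from $\sigma_1$ by at most replacing an $f_a$ by a linked $f_b$. The case $h_i+f_j$ is impossible, because $x_i$ and $x_j$ are different variables.
\end{proof}

\begin{lemma}\label{modtwo}
Modulo $2$, the projectors $p_u$, $u\in\mathcal R$, are linearly independent over $\F_2$, and no four roots of $\mathcal R$ lie in a two-dimensional subspace of $\F_4^{n+1}$.
\end{lemma}
\begin{proof}
Consider a relation among the projectors. Only $h_i$ and $h_j$ contribute to the matrix entry $(j,k)$, with the independent values $\phi^2$ and $1$. So no $h$ occurs. The entries $(a,b)$, $(0,a)$ and $(a,a)$ then exclude in turn the roots $g$, $f$ and $e$.

In $\mathbb P^n(\F_4)$ the $e_a$ lie on the hyperplane $t_0=0$, and no three of them are collinear. The other roots are affine points of the forms $\phi e_a$, $e_a+e_b$ and $e_i+\phi^2e_j+\phi^2e_k$. Any two of these differ in at least two coordinates, so the line through them contains no $e_a$. Thus four collinear roots would fill an affine line. At least two coordinates $t_a,t_b$ would then take all values on it, including $\phi$. So the line would pass through $f_a$ and $f_b$. It would then contain $e_a+\phi^2e_b$, which is not on the list.
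\end{proof}

\subsection{Detection of walls in finite quotients}
Call two roots equivalent if they agree up to sign modulo $4$. For $\lambda\in\Lambda_2$, let $b_4(\lambda)$ be the set of classes for which an odd number of walls separate $o$ from $\lambda o$. It satisfies $b_4(\lambda\mu)=b_4(\lambda)+\lambda b_4(\mu)$.

We use the following case of \cite[Theorem 1.2]{ST}. Let $\Gamma_1$ be a torsion-free cocompact congruence lattice of a Hermitian form over a number field, acting on $\B$ with $n\ge4$. Then the central extension of $\Gamma_1$ by $\Z/2$ given by the reduction of any class in $H^2(\Gamma_1,\Z)$ is residually finite.

\begin{lemma}\label{detect}
There is a subgroup $\Delta$ of finite index in $\Gamma_0$ such that $b_4=0$ on $\Delta\cap\Lambda_2$.
\end{lemma}
\begin{proof}
It suffices to treat one class, represented by a root $u$. Let $\Gamma_1$ be the principal congruence subgroup of level $20$. Consider the complex hyperplanes orthogonal to the integral vectors of norm $1$ congruent to $\pm u$ modulo $4$. Their union is a divisor in $\B$, invariant under $\Gamma_1$ and under complex conjugation. Choose a defining holomorphic function $\Theta$ that is real on $P$.

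If one of these hyperplanes $v^\perp$ is real, then $\overline v=\varepsilon v$ for a root of unity $\varepsilon\equiv1\bmod4$, so $v$ is a root. The other hyperplanes meet $P$ in codimension at least $2$. Hence $\Theta|_P$ changes sign exactly across the walls of our class.

The factor of automorphy $J_\gamma=\Theta\circ\gamma/\Theta$ defines a line bundle on $\B/\Gamma_1$. The pairs $(\gamma,\sqrt{J_\gamma})$ form the central extension given by its Chern class modulo $2$. By \cite{ST}, this extension has a subgroup of finite index which avoids $(1,-1)$. We may assume that the subgroup is invariant under complex conjugation. Let $\Delta$ be its image in $\Gamma_1$. If $\gamma\in\Delta$ is real, its unique lift to the subgroup is fixed by conjugation. Then $\sqrt{J_\gamma}$ is real on $P$, so $J_\gamma(o)>0$, and the number of walls crossed is even.
\end{proof}

\section{Proofs of the main theorems}\label{pf}
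\subsubsection*{Proof of Theorem \ref{MT2}}
Elements of $\Lambda$ preserve $W_0$. So $G_{j+1}\cap\Lambda\subset G_j$ by Lemma \ref{tree}(b), and hence $K\cap\Lambda=H$.

\medskip\noindent\emph{Separation.} Let $x,x'\in W_j$ lie in different $K$-orbits. Take a smooth $G_j$-invariant function equal to $1$ near $G_jx$ and supported in small balls around that orbit, away from $G_jx'$. Correct it by Lemma \ref{solve}, with $\Xi=G_j\{x,x'\}$. We get a bounded $f\in\mathcal O_j$ with $f(x)=1$ and $f(x')=0$. Keep these values at each step of the extension. By \eqref{hat}, $\widehat f$ is bounded, and it separates $x$ from $x'$.

\medskip Fix $o\in W_0$, and pull $d_C$ back from $Y$ to $\B$. Compactness of the closed balls follows from the next two assertions.

\medskip\noindent\emph{A $d_C$-bounded subset of $W_j$ lies within bounded distance of $G_jo$.} With $\ell_c$ as in the proof of Lemma \ref{solve}, put
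\[
\ell=-\log\sum_{g\in G_j}e^{-(2n+2)\ell_{go}}\qquad\text{on }\Omega_j^+.
\]
This function is $G_j$-invariant and has bounded gradient, and $\ell(z)\ge d(\pi_jz,G_jo)-C$. Since $\psi_j$ is bounded, Lemma \ref{solve} gives $f\in\mathcal O_j$ with $f-\ell$ bounded. By \eqref{hat}, $\widehat f$ maps $Y$ to a half-plane, and $\operatorname{Re}\widehat f\ge d(\cdot,G_jo)-C_j$ on $W_j$ for some $C_j$. A holomorphic map to a half-plane is bounded on $d_C$-bounded sets. The assertion follows.

\medskip\noindent\emph{The infimum of $d_C(o,y)$ over $y\notin KW_j$ tends to infinity with $j$.} We adapt Bishop's construction of peak functions \cite{Bi}. Let $y\notin KW_j$ with $j\ge1$, and put $\xi=\Pi_jy\notin W_j$. Take an invariant cut-off function equal to $1$ near $G_j\xi$ and supported in balls of a small fixed radius around that orbit. Then $\psi_j\ge-C$ on its support. Lemma \ref{solve} gives $f\in\mathcal O_j$ with
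\[
f(\xi)=1,\qquad |f(z)|\le Ce^{-d(\pi_jz,\,G_j\pi_j\xi)},\qquad\|f\|_j\le C.
\]
As $T$ is large, \eqref{hat} gives $|\widehat f-f\circ\Pi_j|\le1/10$. Put $g_j=\widehat f/\widehat f(y)$. Then $|g_j|\le C$ and $g_j(y)=1$. Moreover there is a constant $R_1\le T/2$ such that
\begin{equation}\label{local}
|g_j(x)|>1/2\quad\Longrightarrow\quad d(\pi_j\Pi_jx,\,G_j\pi_j\Pi_jy)\le R_1.
\end{equation}
In particular $|g_j(o)|\le1/2$.

If $|g_j(x)|>1/2$, then by \eqref{local} a standard path of bounded length in $Z_j$ joins $\Pi_jx$ to $G_j\Pi_jy$. For $i<j$, apply \eqref{hat} at level $j$ to the sequence of functions defining $g_i$. It gives
\begin{equation}\label{nested}
|g_i(x)-1|=|g_i(x)-g_i(y)|\le C2^{i-j}.
\end{equation}
Now let $y\notin KW_{N^2}$ and $g=\frac1N(g_N+g_{2N}+\dots+g_{N^2})$. At a given point $x$, consider the last term of modulus greater than $1/2$, if there is one. That term is at most $C$ in modulus, and the earlier ones are at most $1+C2^{-N}$ by \eqref{nested}. Hence
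\[
\sup|g|\le1+C/N,\qquad g(y)=1,\qquad|g(o)|\le1/2.
\]
So $d_C(o,y)\to\infty$ as $N\to\infty$, uniformly in $y$.\qed

\subsubsection*{Proof of Theorem \ref{MT3}}
We keep the notation of \S\ref{grp} and use four homomorphisms from $\Lambda_2$ to finite abelian groups. The first is $\det$. The second is the crossing homomorphism $b$ which counts the walls of each colour modulo $2$. The third is $p$, defined by $\lambda\equiv1-2p(\lambda)\bmod4$. The fourth is defined on all of $\Gamma_0$. Reduction at the prime above $5$ maps $\Gamma_0$ to an orthogonal group over $\F_5$, and we let $\vartheta$ be the spinor norm of the reduction. It is trivial on reflections in vectors of norm $1$. It is nontrivial on $-1$, because $-\phi\equiv2$ is not a square in $\F_5$.

Let $\Lambda$ be generated by $H$ and the common kernel of these homomorphisms. For $\lambda\in\Lambda$,
\begin{equation}\label{inL}
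\det\lambda=1,\qquad\vartheta(\lambda)=1,\qquad b(\lambda)\in\mathcal C,\qquad p(\lambda)=\sum_{u\in b(\lambda)}p_u .
\end{equation}
Since $A$ is perfect and $\Lambda_2/\Lambda$ is abelian, Proposition \ref{embed} gives (a).

\medskip\noindent (b). By Minkowski's lemma, a matrix of finite order congruent to $1$ modulo $4$ is trivial. So an element $\lambda\in\Lambda$ of finite order has $\lambda^2=1$. It permutes the walls separating $o$ from $\lambda o$, and those which it moves cancel in $b(\lambda)$. It exchanges the two sides of each remaining wall. These walls therefore contain its fixed set in $P$, and are mutually orthogonal. By Lemma \ref{clique} there are $0$ or $n$ of them. In the first case $p(\lambda)=0$, so $\lambda=1$. In the second case $\lambda$ is a point reflection.

\medskip\noindent (c). Take $\Delta$ as in Lemma \ref{detect}. Shrink it so that it is normal, lies in the principal congruence subgroup of level $20$, and has no nontrivial element moving a point of $\B$ by $2\rho$ or less. Its elements have determinant $1$, and its real elements lie in $\Lambda$. Put $\Gamma=\Lambda\Delta$. This group contains no nontrivial scalars, so we identify it with its image in $\operatorname{Aut}(\B)$.

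Suppose that $\gamma\in\Delta$ and $d(P,\gamma P)<\rho$. The element $\gamma\overline\gamma^{-1}$ is the product of the antiholomorphic reflections in $\gamma P$ and $P$, so it moves a point by less than $2\rho$. We may assume $\overline\Delta=\Delta$, and then $\gamma=\overline\gamma\in\Lambda$. This proves \eqref{collar}.

Let $\gamma\in\lambda\Delta$, with $\lambda\in\Lambda$, be nontrivial and of finite order. As before $\gamma^2=1$, so $\gamma=1-2q$ for an integral idempotent $q\equiv p(\lambda)\bmod2$. The rank of $q$ is even, since $\det\gamma=1$. The codimension of the fixed locus is the dimension of the positive definite eigenspace of $\gamma$. So there are two cases to exclude.

First, suppose that $\ker q$ is a positive line. It is an orthogonal summand of the lattice. The ring of fifth cyclotomic integers is principal, and totally positive units of $\Z[\phi]$ are squares. So $\ker q$ is generated by a vector of norm $1$. Then $-\gamma$ is the reflection in that vector, and $\vartheta(\gamma)\ne1$. This contradicts \eqref{inL}.

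Second, suppose that $q$ has rank $2$. Put $\sigma=b(\lambda)$ and $p=p(\lambda)$. As $\lambda^2\in\Delta$, the set $b_4(\lambda)$ is invariant under $\lambda$. For $u\in\sigma$, it contains an odd number of classes of colour $u$, so $\lambda$ fixes one of them. This means that $pu\in\{0,u\}$ modulo $2$. By \eqref{inL},
\[
\sum_{u\in\sigma}p_u=p=p^2=\sum_{u\in\sigma,\ pu=u}p_u .
\]
By Lemma \ref{modtwo}, all of $\sigma$ lies in the image of $p$, and $|\sigma|\le3$. Elements of $\mathcal C$ have even cardinality, so $\sigma=\{u,u'\}$. Finally $pu=u$ gives $\ip u{u'}\equiv0$. So $u\perp u'$, which contradicts Lemma \ref{clique}.\qed

\subsubsection*{Proof of Theorem \ref{MT1}}
By Higman \cite{Hi}, there is a finitely presented group $A$ containing all finitely presented groups. Apply Theorem \ref{MT3} to $A$, and choose $\Gamma$ for the number $\rho$ of Theorem \ref{MT2}. Then $A\subset\Lambda/H\subset\Gamma/K$.

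The variety $X=\B/\Gamma$ is projective. By (c), its singular locus has codimension at least $3$, and its smooth locus has fundamental group $\Gamma$. Consider the centre of a point reflection in $H$. Its stabilizer in $\Gamma$ lies in $\Lambda$ by \eqref{collar}, and has order $2$ by (b). These centres give finitely many singular points of $X$, of type $\mathbb C^n/\pm1$. Let $\widehat X$ be the blow-up of these points, and let $U$ be its smooth locus. Each exceptional divisor is a $\mathbb P^{n-1}$ contained in $U$. By van Kampen's theorem, $\pi_1(U)=\Gamma/K$. The universal covering of $U$ maps equivariantly to $Y=\B/K$, and $\Gamma/K$ acts freely on its image.

Let $\Sigma$ be a curve of genus $2$, with universal covering the disc $\mathbb D$. Let $M\subset\widehat X\times\Sigma^5$ be the intersection of $n+3$ general very ample divisors. It is a smooth projective surface contained in $U\times\Sigma^5$. By the Lefschetz theorem for smooth quasi-projective varieties \cite[Part II, 1.2]{GMc}, a general linear section of dimension at least $2$ has the same fundamental group as the variety. Thus
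\[
\pi_1(M)=\Gamma/K\times\pi_1(\Sigma)^5,
\]
which proves (ii).

The subschemes of length two in the fibres of $U\times\Sigma^5\to\Sigma^5$ form a family of dimension $2n+5$. Each imposes $2n+6$ conditions on the divisors. Hence $M\to\Sigma^5$ is an embedding. So $\tM\to\mathbb D^5$ is an immersion, and the infinitesimal Carath\'eodory metric of $\tM$ is nondegenerate.

Consider finally the equivariant holomorphic map $\tM\to Y\times\mathbb D^5$. It is proper, because $\pi_1(M)$ acts cocompactly on the source and properly on the target. Two points with the same image lie over the same point of $M$. As $\pi_1(M)$ acts freely on the image, they coincide. By Theorem \ref{MT2}, bounded holomorphic functions separate the points of $\tM$, and its closed Carath\'eodory balls are compact. In particular $d_C$ is a complete distance. This proves (i).\qed

\end{document}
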